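# Host's theorem for homogeneous flows and stiffness of random diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mu$ be an ergodic measure of positive entropy for $s\mapsto bs \bmod 1$. We prove that $\mu$-almost every point equidistributes under the Gauss map. This is the simplest case of a pointwise equidistribution theorem for diagonalizable flows on finite-volume homogeneous spaces, in which the digits of the initial point form an arbitrary nondegenerate stationary process. The main tool is a new invariance principle, proved by an entropy argument. It also shows that a stationary measure for finitely many random $C^1$ diffeomorphisms of a compact manifold, in any dimension, is invariant unless volume is contracted along a nonrandom invariant subbundle.

## 1. Introduction

### 1.1. Previous results

Which singular measures are carried by the generic points of a given dynamical system? The model answer is Host's theorem [Ho], completed by Hochman and Shmerkin [HS2]. If $\mu$ is invariant and ergodic for $T_b(s)=bs\bmod 1$ and has positive entropy, then $\mu$-almost every point is normal in every base multiplicatively independent of $b$.

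Shi [Shi] took up the question for diagonalizable flows on homogeneous spaces. He answered it for Haar measure on certain expanding unipotent subgroups. For fractal measures, the best known results are of two kinds.

* **General invariant measures.** For $\mu$ as in Host's theorem, Einsiedler, Fishman and Shapira [EFS] proved that the continued fraction of $\mu$-almost every point contains every finite pattern. This gives no frequencies. Hochman and Shmerkin [HS2, §1.3.3] asked about Gauss normality, with the Cantor set as a test case, and noted that their method does not seem to apply.
* **Independent or Markov digits.** Simmons and Weiss [SiW] proved genericity for self-similar measures. This was extended to Markov constructions in [PS] and to Shi's general setting in [PSS]. Effective equidistribution is known for self-similar measures [BHZ] and their $C^{1+\alpha}$ images [Shao].

We prove equidistribution with no independence or mixing assumption.

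### 1.2. The equidistribution theorem

We use Shi's setting. Let $\Gamma$ be a lattice in a Lie group $L$, let $G\le L$ be connected and semisimple, and let $(a_t)$ be an Ad-diagonalizable one-parameter subgroup of $G$. Let $U$ be a connected subgroup of the unstable horospherical subgroup of $a_1$ in $G$, normalized by $(a_t)$.

For a finite-dimensional real representation $V$ of $G$, let $\pi_+$ be the spectral projection of $a_1$ for the eigenvalues $>1$. We assume that $U$ is **expanding**: if $V^G=0$ and $v\in V\setminus\{0\}$, then the polynomial map $u\mapsto\pi_+(uv)$ on $U$ is not identically zero. An example is the group $U\cong M_{m\times n}(\mathbb R)$ of block unipotent matrices in $\mathrm{SL}_{m+n}(\mathbb R)$, with $a_t=\mathrm{diag}(e^{t/m}I_m,e^{-t/n}I_n)$; see [Shi, §1].

By Ratner's theorem [Rat], each orbit closure $\overline{Gx}\subset L/\Gamma$ is homogeneous and carries a homogeneous probability measure $m_{\overline{Gx}}$.

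Put $\delta_t(u)=a_{-t}ua_t$. Let $K$ be any compact group of automorphisms of $U$ commuting with all $\delta_t$. For $i$ in a finite alphabet $A$, fix a contraction
$$\psi_i(u)=\delta_{\tau_i}(k_i(u))\,b_i,\qquad \tau_i>0,\quad k_i\in K,\quad b_i\in U.$$
No separation condition is imposed.

Let $\sigma$ be the shift on $\Omega=A^{\mathbb Z}$. Write $\omega^-=(\omega_n)_{n\le0}$ for the past and $\omega^+=(\omega_n)_{n\ge1}$ for the future. Define
$$u(\omega)=\lim_{n\to\infty}\psi_{\omega_1}\circ\dots\circ\psi_{\omega_n}(e).$$
Given a $\sigma$-invariant probability measure $\mathbb P$, let $\mu_{\omega^-}$ be the conditional law of $u(\omega)$ given $\omega^-$. Call $\mathbb P$ **nondegenerate** if, almost surely, $\mu_{\omega^-}$ is not carried by a coset $Su$ of a proper connected subgroup $S<U$ normalized by $(a_t)$.

If the $\delta_t$ are scalar maps of $U\cong\mathbb R^d$, this says that $\mu_{\omega^-}$ is not carried by an affine hyperplane.

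**Theorem A.** *Let $\mathbb P$ be nondegenerate and let $x\in L/\Gamma$. Let $\varphi$ be the identity of $U$ or, if the $\delta_t$ are scalar, any $C^1$ diffeomorphism of $U$. Then for $\mathbb P$-almost every $\omega$,*
$$\frac1T\int_0^T F\big(a_t\,\varphi(u(\omega))\,x\big)\,dt\longrightarrow\int F\,dm_{\overline{Gx}}\qquad\text{for all }F\in C_c(L/\Gamma).$$

**Corollary 1 (Host's theorem for the Gauss map).** *Let $\beta>1$ be real, and let $\mu$ be an invariant ergodic probability measure of positive entropy for $s\mapsto\beta s\bmod1$. Let $\varphi$ be a $C^1$ diffeomorphism of $\mathbb R$. For $\mu$-almost every $s$, every finite pattern occurs in the continued fraction of $\varphi(s)$ with the frequency given by the Gauss measure.*

**Corollary 2.** *Let $b\ge2$ be an integer and let $\mu$ be a $T_b$-invariant probability measure on $\mathbb T^{mn}$. Suppose that $\mu$ is ergodic with entropy greater than $(mn-1)\log b$, or that $\mu$ is a product of ergodic measures of positive entropy on $\mathbb T$. Then for every lattice $\Gamma<\mathrm{SL}_{m+n}(\mathbb R)$, every $x$, and $\mu$-almost every matrix $s\in[0,1)^{mn}$, the point $\left(\begin{smallmatrix}I&s\\0&I\end{smallmatrix}\right)x$ equidistributes under $\mathrm{diag}(e^{t/m}I_m,e^{-t/n}I_n)$.*

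Theorem A also contains [Shi, Theorem 1.2]; see §6. It gives no rate of convergence, and it does not address curves, for which see [SoW].

### 1.3. The invariance principle

Let $X$ be a $d$-dimensional Riemannian manifold that is *locally doubling*: every ball of radius $r\le1$ is covered by a uniformly bounded number of balls of radius $r/2$. Compact manifolds qualify, and so does $L/\Gamma$ with a metric induced by a right-invariant metric on $L$. Let $(f_i)_{i\in A}$ be bi-Lipschitz $C^1$ diffeomorphisms of $X$.

A **stationary system** is a random pair $(\omega,y)\in\Omega\times X$ whose law is invariant under $(\omega,y)\mapsto(\sigma\omega,f_{\omega_1}y)$. Write $f^n_\omega=f_{\omega_n}\circ\dots\circ f_{\omega_1}$. By Oseledets' theorem, almost surely the limit
$$\chi(\omega^+,y,W)=\lim_{n\to\infty}\frac1n\log\mathrm{Jac}\big(D_yf^n_\omega|_W\big)$$
exists for every subspace $W\subset T_yX$. Define
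$$\theta(\omega^-,y)=\sup_{W\subset T_yX}\mathbb E\big[-\chi(\omega^+,y,W)\,\big|\,\omega^-,y\big]\ \ge0.$$
This is the largest mean rate of volume contraction on a subspace chosen *without knowledge of the future*. We write $H$ for Shannon entropy and $I$ for mutual information.

**Theorem B.** *Suppose that, in a stationary system, $y$ and $\omega^+$ are conditionally independent given $\omega^-$. Then*
$$I(y;\omega_0\mid\omega^+)\le d\cdot\mathbb E\,\theta .$$
*In particular, if $\theta=0$ almost surely, then $y$ and $\omega^-$ are conditionally independent given $\omega^+$.*

**Theorem C (stiffness).** *Let $(p_i)$ be a positive probability vector and let $\nu=\sum_ip_i(f_i)_*\nu$ be a stationary probability measure on $X$. Then $\nu$ is invariant under every $f_i$, or there is a measurable field of subspaces $E(y)\subset T_yX$ such that $Df_i\,E(y)=E(f_iy)$ almost everywhere for all $i$, and*
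$$\sum_ip_i\int\log\mathrm{Jac}\big(D_yf_i|_{E(y)}\big)\,d\nu(y)<0.$$

For example, if the $f_i$ preserve the Riemannian volume and $\nu$ is ergodic, then $\nu$ is invariant as soon as there is no proper nonzero invariant measurable subbundle.

The classical invariance principle [Le, Cr, AV] requires that there be no negative Lyapunov exponent. In the presence of negative exponents, stiffness was proved for homogeneous actions in [BFLM, BQ1, EL], for $C^2$ surface diffeomorphisms in [BRH1], and for smooth systems in higher dimension under uniform expansion hypotheses in [BEFRH]. See also [BZ], and the recent entropy and dimension formulas in [BRH2, BL].

Theorem C holds in every dimension and in class $C^1$, with no uniform expansion or Lyapunov gap. To my knowledge Theorems A, B and C are new in this generality, and Corollary 1 is new already for $\beta=2$ and $\varphi=\mathrm{id}$.

### 1.4. The idea

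Consider a random walk by $\mathrm{SL}_2(\mathbb Z)$ on $\mathbb T^2$, and let $H(r)$ be the entropy of a stationary measure at scale $r$. A long random product of norm $R$ pulls $r$-squares back to $(r/R)\times(rR)$ rectangles. Two independent products typically give transverse rectangles. By submodularity, the two corresponding entropies add up to at least $H(r/R)+H(rR)-O(1)$.

The entropy lost by applying the product is therefore bounded by a second difference of $H$, up to $O(1)$. Second differences average to zero over scales. So the Furstenberg entropy vanishes, and the measure is invariant.

In general we replace submodularity by a Brascamp–Lieb inequality. We replace independence by the fact that the past of a stationary process carries only $o(n)$ information about the next $n$ symbols.

The decomposition over scales follows the local entropy averages of [HS1]. The use of projection inequalities for random walks is inspired by Bénard and He [BH]. The height functions in §4 are logarithmic versions of those in [BQ2] and [Shi].

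## 2. Proof of Theorems B and C

We repeatedly use that $H(\beta\mid\alpha)\le\log N$ if $\alpha$ determines $\beta$ up to $N$ choices.

### 2.1. Information rates

For a stationary system put $y_n=f_\omega^ny$ and $\omega_k^n=(\omega_k,\dots,\omega_n)$. Set
$$h^+=I(y;\omega_1\mid\omega^-),\qquad h^-=I(y;\omega_0\mid\omega^+).$$

**Lemma 2.1.** *We have $\frac1nI(y;\omega_1^n)\to h^+$ and $\frac1nI(y_n;\omega_1^n)\to h^-$. Moreover, $h^+=0$ if and only if $y$ and $\omega^+$ are independent given $\omega^-$. Likewise, $h^-=0$ if and only if $y$ and $\omega^-$ are independent given $\omega^+$.*

*Proof.* Given the intermediate symbols, the positions at two times determine each other. The chain rule and stationarity therefore give
$$I(y;\omega_1^n)=\sum_{k=1}^nI(y_{k-1};\omega_k\mid\omega_1^{k-1})=\sum_{k=1}^nI(y;\omega_1\mid\omega_{2-k}^0),$$
$$I(y_n;\omega_1^n)=\sum_{k=1}^nI(y_k;\omega_k\mid\omega_{k+1}^n)=\sum_{k=1}^nI(y;\omega_0\mid\omega_1^{n-k}).$$
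The limits follow from martingale convergence. The same computation gives $I(y;\omega_1^n\mid\omega^-)=nh^+$ and $I(y;\omega_{1-n}^0\mid\omega^+)=nh^-$, which proves the rest. ∎

### 2.2. Linear estimates

For a bounded random vector $v$ in a Euclidean space, let $[v]_t$ be the cube containing $v$ in a grid of side $e^{-t}$. Put $H_t(v)=H([v]_t)$. If $B$ is an isomorphism between $d$-dimensional Euclidean spaces, then
$$|H_t(Bv)-H_t(v)|\le d\log\max(\|B\|,\|B^{-1}\|)+O_d(1).\tag{1}$$

The next lemma is an entropy form of a Brascamp–Lieb inequality of Bennett, Carbery, Christ and Tao [BCCT]. We include a proof following their induction.

**Lemma 2.2.** *Let $\pi_j:V\to V_j$ be finitely many linear maps of Euclidean spaces. Suppose that $c_j\ge0$ and $\dim W\le\sum_jc_j\dim\pi_jW$ for all subspaces $W\subset V$. Then there is $C$ such that*
$$H_t(v)\le\sum_jc_jH_t(\pi_jv)+C$$
*for all $t$ and all bounded random vectors $v\in V$.*

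*Proof.* By scaling, take $t=0$. We use induction on $\dim V$, the case $V=0$ being trivial. The hypothesis consists of finitely many distinct linear constraints on $(c_j)$. So the admissible weights form a polyhedron, and each of its points dominates a convex combination of vertices. We may thus assume that $(c_j)$ is a vertex.

Suppose that no proper nonzero $W$ gives equality. Then exactly one $c_j$ is nonzero. For this $j$, the map $\pi_j$ is injective and $c_j\ge1$, so (1) applies.

Otherwise, let $W$ be a proper nonzero subspace giving equality. The hypothesis holds for the maps $\pi_j|_W$, and also for the maps $V/W\to V_j/\pi_jW$. Put $\xi=[v\bmod W]_0$. Given $\xi$, the vector $v$ lies within $O(1)$ of a fixed coset of $W$. Induction yields
$$H_0(v)\le H(\xi)+H([v]_0\mid\xi)\le\sum_jc_j\Big(H_0(\pi_jv\bmod\pi_jW)+H([\pi_jv]_0\mid\xi)\Big)+O(1).$$
Each of $\xi$ and $[\pi_jv]_0$ determines $[\pi_jv\bmod\pi_jW]_0$ up to $O(1)$ choices. Hence the bracket is at most $H_0(\pi_jv)+O(1)$. ∎

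For isomorphisms $B_1,\dots,B_M$ with a common $d$-dimensional domain, define the *entropy defect*
$$\mathcal D(B_1,\dots,B_M)=\sup_v\ \limsup_{T\to\infty}\frac1T\int_0^T\Big(H_t(v)-\frac1M\sum_{j=1}^MH_t(B_jv)\Big)dt,$$
where $v$ ranges over bounded random vectors. By (1), for any isomorphisms $O_0,\dots,O_M$,
$$\mathcal D(O_1B_1O_0,\dots,O_MB_MO_0)=\mathcal D(B_1,\dots,B_M)+O_d\Big(1+\max_{j,\pm}\log\|O_j^{\pm1}\|\Big).\tag{2}$$

**Lemma 2.3.** *Let $\Lambda_1,\dots,\Lambda_M$ be positive definite symmetric operators on $\mathbb R^d$. Put*
$$\chi_j(W)=\lim_n\frac1n\log\mathrm{Jac}(\Lambda_j^n|_W),\qquad\vartheta=\max_W\Big(-\frac1M\sum_j\chi_j(W)\Big)\ge0.$$
*Then $\limsup_n\frac1n\mathcal D(\Lambda_1^n,\dots,\Lambda_M^n)\le d\vartheta$.*

*Proof.* Choose $c>\vartheta$ so that all eigenvalues lie in $(e^{-c},e^c)$. Let $\pi_{j,s}$ be the spectral projection of $\Lambda_j$ for the eigenvalues $\ge e^s$. The number of growth exponents of $\Lambda_j^n$ on $W$ that are at least $s$ equals $\dim\pi_{j,s}W$. Therefore
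$$\chi_j(W)=\int_{-c}^c\dim\pi_{j,s}W\,ds-c\dim W.\tag{3}$$
It follows that, for every $W$,
$$(c-\vartheta)\dim W\le\frac1M\sum_j\int_{-c}^c\dim\pi_{j,s}W\,ds.\tag{4}$$
Only finitely many distinct projections occur here.

Fix an even integer $q$, let $n$ be large, and put $m=2cn/q$. Implied constants may depend on the $\Lambda_j$ and $c$, but not on $n$ or $v$. For an orthogonal projection $\pi$ set
$$e_T(\pi)=\frac1{mT}\int_0^TH\big([\pi v]_{t+m}\,\big|\,[v]_t\big)\,dt.$$
The integrand is at most $dm+O(1)$. So $e_T(\pi)\le d+O(1/m)$, and a fixed shift of the interval of integration changes $e_T(\pi)$ by $o_T(1)$.

By (4), Lemma 2.2 applies to the conditional laws of $v$ given $[v]_t$. It gives
$$(c-\vartheta)\,e_T(\mathrm{id})\le\frac1M\sum_j\int_{-c}^ce_T(\pi_{j,s})\,ds+O(1/m).\tag{5}$$

Fix $j$. For $0\le l\le q$ let $s_l=-c+2cl/q$ and $\xi_l=[\pi_{j,s_l}v]_{t+ns_l}$. Thus $\xi_0=[v]_{t-cn}$.

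Since $\|\pi_{j,s}\Lambda_j^{-n}\|\le e^{-ns}$, the cube $[\Lambda_j^nv]_t$ determines $(\xi_0,\dots,\xi_q)$ up to $O_q(1)$ choices. Also, $[v]_{t+ns_{l-1}}$ determines $(\xi_0,\dots,\xi_{l-1})$ up to $O_q(1)$ choices. By the chain rule,
$$H_t(\Lambda_j^nv)\ge H_{t-cn}(v)+\sum_{l=1}^qH\big(\xi_l\,\big|\,[v]_{t+ns_{l-1}}\big)-O_q(1).$$
Average over $t$. Since $s\mapsto\pi_{j,s}$ has at most $d$ jumps, we obtain
$$\frac1T\int_0^T\big(H_t(\Lambda_j^nv)-H_{t-cn}(v)\big)dt\ge n\int_{-c}^ce_T(\pi_{j,s})\,ds-O(n/q)-O_q(1)-o_T(1).$$
On the other hand, splitting $[t-cn,t]$ into $q/2$ steps of length $m$ gives
$$\frac1T\int_0^T\big(H_t(v)-H_{t-cn}(v)\big)dt\le cn\,e_T(\mathrm{id})+o_T(1).$$
Subtract, average over $j$, and use (5). This gives
$$\mathcal D(\Lambda_1^n,\dots,\Lambda_M^n)\le d\vartheta n+O(n/q)+O_q(1).$$
Divide by $n$, let $n\to\infty$, and then let $q\to\infty$. ∎

### 2.3. Proof of Theorem B

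**Step 1: several futures.** Fix $M$. Given $(\omega^-,y)$, sample independent futures $\omega^{(1)},\dots,\omega^{(M)}$ from the conditional law of $\omega^+$ given $\omega^-$. By hypothesis, each triple $(\omega^-,\omega^{(j)},y)$ has the law of the original system.

Let $w_j$ be the word formed by the first $n$ symbols of $\omega^{(j)}$, and let $f_{w_j}$ be the corresponding composition. Put $\mathbf w=(w_1,\dots,w_M)$. Then
$$I(y;\mathbf w)\le I(\omega^-;\mathbf w)\le M\big(H(\omega_1^n)-nH(\omega_1\mid\omega^-)\big)=o(n).$$
By Lemma 2.1, for each $j$,
$$H(\mathbf w\mid y)-H(\mathbf w\mid f_{w_j}y)=I(f_{w_j}y;\mathbf w)-I(y;\mathbf w)\ge nh^--o(n).\tag{6}$$

**Step 2: charts.** Fix $n$. Since the maps are $C^1$, every point of $X$ has an open neighbourhood with a bounded chart $y\mapsto v(y)\in\mathbb R^d$ and invertible matrices $(B_w)_{w\in A^n}$ such that, up to a factor $2$,
$$\mathrm{dist}(y,y')\asymp|v(y)-v(y')|,\qquad \mathrm{dist}(f_wy,f_wy')\asymp|B_w(v(y)-v(y'))|.\tag{7}$$
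Choose a finite Borel partition $\mathcal C$ of $X$ in which one exceptional cell has probability at most $1/n$, and every other cell lies in such a neighbourhood. Let $\zeta=(\mathbf w,\mathcal C(y))$, a random variable with finitely many values.

Put $Y_n=0$ on the exceptional cell. Elsewhere put $Y_n=\mathcal D(B_{w_1},\dots,B_{w_M})$, using the matrices of the cell $\mathcal C(y)$.

**Step 3: an identity at scale $r$.** For small $r=e^{-t}$, let $\mathcal P_r$ be a Voronoi partition of a maximal $r$-separated subset of $X$. By local doubling, a set of diameter at most $Rr\le\frac12$, with $R\ge2$, meets at most $R^{O(1)}$ cells. Put
$$\alpha=\mathcal P_r(y),\qquad\beta_j=\mathcal P_r(f_{w_j}y).$$
These variables have the same law $p$. For small $r$ they determine each other up to $e^{O(n)}$ choices.

We claim that $H(\alpha\mid\beta_j)=H(\beta_j\mid\alpha)$. The difference is the expectation of the integrable function $\log p(\beta_j)-\log p(\alpha)$. This expectation vanishes when $\log p$ is replaced by $\max(\log p,-N)$. Dominated convergence proves the claim.

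Now expand $I(\alpha;\zeta\mid\beta_j)$ and $I(\beta_j;\zeta\mid\alpha)$, each in both ways, and subtract. We get
$$H(\zeta\mid\alpha)-H(\zeta\mid\beta_j)=H(\alpha\mid\beta_j,\zeta)-H(\beta_j\mid\alpha,\zeta).\tag{8}$$
As $t\to\infty$ the cell diameters tend to zero, so the left side tends to $H(\zeta\mid y)-H(\zeta\mid f_{w_j}y)$. This limit equals the left side of (6), because $\mathcal C(y)$ is a function of $y$ and also a function of $(\mathbf w,f_{w_j}y)$.

Evaluate the right side of (8) separately for each value of $\zeta$. The exceptional cell contributes $\frac1n\cdot O(n)=O(1)$. On any other cell, (7) shows that $\alpha$ and $[v]_t$ determine each other up to $O(1)$ choices, and so do $\beta_j$ and $[B_{w_j}v]_t$. The conditional value is therefore
$$H_t(v)-H_t(B_{w_j}v)+O(1),$$
where $v=v(y)$ has its conditional law given $\zeta$. The constants do not depend on $n$ or $t$.

Average over $j$ and over $t\in[0,T]$, and let $T\to\infty$. With (6), this gives
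$$nh^--o(n)\le\mathbb E\,Y_n+O(1).\tag{9}$$

**Step 4: let $n\to\infty$.** Differentiating (7) and using (2), we have, off the exceptional cell,
$$Y_n=\mathcal D(D_yf_{w_1},\dots,D_yf_{w_M})+O(1).$$
By Oseledets' theorem there are, almost surely, positive definite symmetric operators $\Lambda_j$ on $T_yX$ with
$$\big\|(D_yf_{w_j}\,\Lambda_j^{-n})^{\pm1}\big\|=e^{o(n)}.$$
By (2) and Lemma 2.3,
$$\limsup_n\frac{Y_n}{n}\le d\,\theta_M,\qquad\text{where }\ \theta_M=\max_W\Big(-\frac1M\sum_{j=1}^M\chi(\omega^{(j)},y,W)\Big).$$
The variables $Y_n/n$ are uniformly bounded. So (9) and Fatou's lemma give $h^-\le d\,\mathbb E\,\theta_M$.

**Step 5: let $M\to\infty$.** Condition on $(\omega^-,y)$ and fix $\varepsilon>0$. By (3), the bounded function $\chi$ is lower semicontinuous in $W$. By monotone convergence, each subspace has a neighbourhood $O$ in its Grassmannian such that
$$\mathbb E\Big[\sup_{W\in O}-\chi(\omega^+,y,W)\,\Big|\,\omega^-,y\Big]\le\theta+\varepsilon.$$
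Cover the Grassmannians by finitely many such sets and apply the law of large numbers to each. This shows that $\limsup_M\theta_M\le\theta$ almost surely. Hence $h^-\le d\,\mathbb E\,\theta$. The last assertion of the theorem follows from Lemma 2.1. ∎

### 2.4. Proof of Theorem C

Take the two-sided stationary random walk with position law $\nu$. Here $\omega^+$ is independent of $(\omega^-,y)$. Put
$$\bar\chi(y,W)=\mathbb E\,\chi(\omega^+,y,W),\qquad m(y)=\min_W\bar\chi(y,W)=-\theta.$$
The minimum exists by lower semicontinuity.

If $m=0$ almost everywhere, Theorem B gives $I(y;\omega_0)=0$. The law of $y$ given $\omega_0=i$ is $(f_i)_*\nu$, so $\nu$ is invariant.

Suppose instead that $\int m\,d\nu<0$. By (3),
$$\bar\chi(y,W+W')+\bar\chi(y,W\cap W')\le\bar\chi(y,W)+\bar\chi(y,W').$$
So a sum of minimizers is a minimizer. Let $E(y)$ be the largest one; it is $\nu$-measurable by the measurable selection theorem. We have
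$$m(y)=\sum_ip_i\,\bar\chi\big(f_iy,Df_iE(y)\big)\ge\sum_ip_i\,m(f_iy).$$
By stationarity both sides have the same integral, so equality holds almost everywhere. Thus $Df_iE(y)$ is a minimizer, and $Df_iE(y)\subset E(f_iy)$. Integrating dimensions shows that these inclusions are equalities.

Finally, the logarithmic Jacobian along $E$ is a bounded additive cocycle. Its mean is therefore $\int\bar\chi(y,E(y))\,d\nu=\int m\,d\nu<0$. ∎

## 3. Preparations for Theorem A

We may assume that $\mathbb P$ is ergodic. Indeed, the ergodic component is determined by the past, so passing to it does not change $\mu_{\omega^-}$. By Ratner's theorem we may also assume that $L$ is connected and that $Gx$ is dense in $L/\Gamma$.

The group $U$ is simply connected and nilpotent. Polynomials on $U$ are taken in exponential coordinates. Put
$$t_n=\tau_{\omega_1}+\dots+\tau_{\omega_n},\qquad\kappa_n=k_{\omega_1}\cdots k_{\omega_n},\qquad u_n=\psi_{\omega_1}\circ\dots\circ\psi_{\omega_n}(e),$$
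and let $\mathcal F_n$ be the $\sigma$-algebra generated by $(\omega_k)_{k\le n}$. Then
$$u(\omega)=\delta_{t_n}\kappa_n\big(u(\sigma^n\omega)\big)\,u_n.\tag{10}$$

**Lemma 3.1.** *Almost surely, $\mu_{\omega^-}$ gives zero mass to the zero set of every nonzero polynomial on $U$.*

*Proof.* Grade polynomials by their weight under the dilations $\delta_{-t}$. Let $\mathcal R$ be the finite-dimensional space of polynomials of weighted degree at most a given bound. It is preserved by $K$, by the dilations, and by the translations $R_uP=P(\,\cdot\,u)$. Translations do not change the top-degree part of a polynomial.

Let $\mathcal I(\omega)\subset\mathcal R$ consist of the polynomials vanishing $\mu_{\omega^-}$-almost everywhere. We first show that $\mathcal I=0$.

The map $P\mapsto P\circ\psi_{\omega_1}$ injects $\mathcal I(\omega)$ into $\mathcal I(\sigma\omega)$. It is almost surely onto, since the two dimensions have the same law. Put $\mathcal J(\omega)=R_{u(\omega)}\mathcal I(\omega)$. By (10),
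$$\mathcal J(\sigma^n\omega)=\mathcal J(\omega)\circ\delta_{t_n}\kappa_n.$$
Every accumulation point of this sequence in the Grassmannian is a graded subspace. By Poincaré recurrence, $\mathcal J(\omega)$ is itself graded. It is therefore spanned by the top-degree parts of the elements of $\mathcal I(\omega)$, and so depends only on $\omega^-$.

Fix a typical past. Then $R_u\mathcal I=\mathcal J$ for $\mu_{\omega^-}$-almost every $u$. Hence $\mu_{\omega^-}$ is carried by a coset $Su$ of $S=\{s:R_s\mathcal J=\mathcal J\}$. This subgroup is algebraic, hence connected. It is normalized by $(a_t)$ because $\mathcal J$ is graded. Nondegeneracy forces $S=U$. So $\mathcal I$ is translation invariant. Its elements have a common zero, so $\mathcal I=0$.

By compactness and upper semicontinuity, it follows that
$$\rho(\omega):=\max_{P\in\mathcal R,\ \|P\|=1}\mu_{\omega^-}(P=0)<1.$$
By recurrence, almost surely $\rho(\sigma^n\omega)$ does not tend to $1$.

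Fix a typical past again, and let $P\in\mathcal R$ be nonzero. The conditional probability of $\{P(u(\omega))=0\}$ given $\omega_1^n$ is at most $\rho(\sigma^n\omega)$. By Lévy's zero–one law, it tends to $1$ almost surely on that event. The event therefore has probability zero. ∎

We follow the orbit through the $\mathcal F_k$-measurable points
$$x_k=a_{t_k}\varphi(u_k)x.$$
Let $D_k$ and $D$ be the derivatives of $\varphi$ at $u_k$ and $u(\omega)$. If $\varphi=\mathrm{id}$, both denote the identity automorphism. Then $D_k\to D$. All $D_k\kappa_k$ lie in a fixed compact set $\mathcal E$ of automorphisms of $U$ commuting with the $\delta_t$.

By (10), its analogue for finite words, and uniform differentiability,
$$x_{k+n}=g_{k,n}x_k,\qquad g_{k,n}=a_{t_n(\sigma^k\omega)}\cdot D_k\kappa_k\big(u_n(\sigma^k\omega)\big)\cdot o(1),\tag{11}$$
$$a_{t_k}\varphi(u(\omega))x=o(1)\cdot D_k\kappa_k\big(u(\sigma^k\omega)\big)\,x_k.\tag{12}$$
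Here $o(1)$ denotes an element of $U$ tending uniformly to $e$ as $k\to\infty$. It is trivial if $\varphi=\mathrm{id}$.

Fix a compact symmetric set $\mathcal G\subset G$ that contains $e$ and all $g_{k,1}$, and satisfies
$$a_t\varphi(u(\omega))x\in\mathcal Gx_k\qquad(t_k\le t\le t_{k+1}).\tag{13}$$
Then $g_{k,n}\in\mathcal G^n$.

**Lemma 3.2.** *Let $V$ be a normed representation of $G$ with $V^G=0$. There is $\lambda>0$ with the following property. For each $\varepsilon>0$ there is a set $\Omega_\varepsilon$ of pasts, of probability at least $1-\varepsilon$, such that for all large $n$, all $k\ge k_0(n)$ and all unit vectors $v$,*
$$\mathbb P\big(\|g_{k,n}v\|<e^{\lambda n}\,\big|\,\mathcal F_k\big)\le\varepsilon\qquad\text{whenever }(\sigma^k\omega)^-\in\Omega_\varepsilon.$$

*Proof.* Since $U$ is expanding, the polynomial maps $u\mapsto\pi_+(E(u)v)$, with $E\in\mathcal E$ and $\|v\|=1$, form a compact family not containing $0$. By Lemma 3.1 and compactness, almost surely
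$$\sup_{E,v}\ \mu_{\omega^-}\{u:\|\pi_+(E(u)v)\|\le r\}\to0\qquad(r\to0).$$
Choose $r>0$ so that this supremum is at most $\varepsilon$ on a set $\Omega_\varepsilon$ of probability at least $1-\varepsilon$.

By (10), $a_{t_n}E(u_n)$ and $a_{t_n}E(u(\omega))$ differ by a bounded left factor. So there are $c,\lambda>0$, independent of $\varepsilon$, such that
$$\|a_{t_n}E(u_n)v\|\ge c\,e^{2\lambda n}\|\pi_+(E(u(\omega))v)\|.$$
Apply this to $\sigma^k\omega$ and $E=D_k\kappa_k$, and use (11). ∎

## 4. The cusp and the singular sets carry no mass

Call $\nu$ an **orbit limit** of $\omega$ if it is a weak-$*$ limit point, as $T\to\infty$, of the uniform measures on $\{a_t\varphi(u(\omega))x:0\le t\le T\}$.

**Proposition 4.1.** *Almost surely, the empirical measures of $(x_k)$ are tight, and every orbit limit is a probability measure carried by points with dense $G$-orbit.*

### 4.1. A drift lemma

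Fix $V$ and $\lambda$ as in Lemma 3.2, and constants $C_0\ge c_0>0$. Call a function $f:Gx\to[0,\infty)$ **$(n,q)$-repelling on** $Z\subset L/\Gamma$ if the following two conditions hold.

* **(a)** $|f(gy)-f(y)|\le C_0$ for all $g\in\mathcal G$ and $y\in Gx$.
* **(b)** There is $R$ with the following property. For each $y\in Z\cap Gx$ with $f(y)\ge R$, there are at most $q$ nonzero vectors in $V$ such that $f(gy)\le f(y)-c_0n$ whenever $g\in\mathcal G^n$ expands each of them by a factor at least $e^{\lambda n}$.

Write $\bar d$ for upper density in $\mathbb N$.

**Lemma 4.2.** *There is $C_1=C_1(C_0,c_0)$ such that, given $q$ and $\varepsilon>0$, the following holds for all large $n$. If $f$ is $(n,q)$-repelling on $Z$, then for some $R'$, almost surely*
$$\bar d\{k:f(x_k)\ge R'\}\le C_1\big(\varepsilon+\bar d\{k:x_k\notin Z\}\big).$$

*Proof.* Apply Lemma 3.2 with $\varepsilon/q$. Choose $R'$ and a $C^2$ function $\Phi$ such that $\Phi=0$ on $[0,R]$, $\Phi'=1$ on $[R',\infty)$, and $0\le\Phi''\le\varepsilon/n$. Put $\xi_k=\Phi(f(x_{k+n}))-\Phi(f(x_k))$. Then $|\xi_k|\le C_0n$, and Taylor's formula gives
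$$\xi_k\le\Phi'(f(x_k))\big(f(x_{k+n})-f(x_k)\big)+C_0^2n\varepsilon.$$
Call $k$ *bad* if $x_k\notin Z$ or $(\sigma^k\omega)^-\notin\Omega_{\varepsilon/q}$. For large $k$, conditions (a) and (b) give
$$\tfrac1n\,\mathbb E[\xi_k\mid\mathcal F_k]\le-c_0\Phi'(f(x_k))+(c_0+C_0)\big(\varepsilon+\mathbf 1_{k\text{ bad}}\big)+C_0^2\varepsilon.$$
The sums $\sum_{k<N}\xi_k$ telescope and are bounded below. The averages of $\xi_k-\mathbb E[\xi_k\mid\mathcal F_k]$ tend to zero almost surely, because these are bounded martingale differences along each residue class modulo $n$. By Birkhoff's theorem, the bad times have upper density at most $\varepsilon+\bar d\{k:x_k\notin Z\}$. Averaging the last inequality over $k$ proves the lemma. ∎

### 4.2. Tightness

We use the standard reduction based on Margulis' arithmeticity theorem; see [BQ2, §6] and [Shi, proof of Lemma 4.1]. After passing to a finite cover, $L/\Gamma$ has a proper equivariant map to a finite product of spaces of two types:

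* $\mathrm{SL}_N(\mathbb R)/\mathrm{SL}_N(\mathbb Z)$;
* $S/\Gamma_S$, where $S$ is adjoint simple of real rank one and $\Gamma_S$ is a nonuniform lattice.

It suffices to prove tightness in each factor on which $G$ acts nontrivially. By Lemma 4.2, we need only construct, for each large $n$, a function that is $(n,q)$-repelling everywhere and has relatively compact sublevel sets in that factor. The data $V,q,C_0,c_0$ must not depend on $n$.

**The space of lattices.** Decompose each exterior power of $\mathbb R^N$ into irreducible $G$-modules $V_j$. Let $e^{\gamma_j}$ be the top eigenvalue of $a_1$ on $V_j$. Then $\gamma_j>0$ unless $V_j$ is trivial, in which case $\gamma_j=0$. Let $V$ be the sum of the nontrivial $V_j$, and let $\gamma=\max_j\gamma_j$. For $v=\sum_jv_j$ put
$$|v|_t=\max_je^{t\gamma_j}\|v_j\|.$$

Fix a compact neighbourhood $B$ of $e$ in $G$. By irreducibility, $|v|_t\asymp\sup_{h\in B}\|a_thv\|$ uniformly for $t\ge0$. The functions $h\mapsto\|a_thv\|^2$ lie in a fixed finite-dimensional space of analytic functions on $G$. By compactness, the supremum over $B$ of a product of two such functions is comparable to the product of their suprema.

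For a subspace $W$ rational with respect to a lattice $y$, let $v_W$ be the wedge of a basis of $W\cap y$. The covolume inequality [EMM, Lemma 5.6] says that $\|gv_{W\cap W'}\|\,\|gv_{W+W'}\|\le\|gv_W\|\,\|gv_{W'}\|$ for all $g$. Hence there is $C_2$ with
$$|v_{W\cap W'}|_t\,|v_{W+W'}|_t\le C_2^2\,|v_W|_t\,|v_{W'}|_t\qquad(t\ge0).\tag{14}$$

For small $r>0$ and $i=\dim W$, define
$$\mathrm{ht}(W)=\inf\{t\ge0:|v_W|_t\ge r^{i(N-i)}\},\qquad f(y)=\sup_W\mathrm{ht}(W).$$
An element of $\mathcal G$ fixes the trivial components of a vector and changes the norms of the others by bounded factors. So it changes each height by at most a constant $C_0$ independent of $r$.

For small $r$ we have $f(x)=0$. Thus $f$ is finite on $Gx$ and satisfies (a). Its sublevel sets are relatively compact by Mahler's criterion.

Take $r$ so small that also $\gamma^{-1}\log(1/(C_2r))>3C_0n$. Suppose that $t:=f(y)-3C_0n\ge0$. We claim that at most one subspace of each dimension has height greater than $t$.

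Suppose $W\ne W'$ were two such subspaces of dimension $i$. Their intersection and sum have dimensions $i-l$ and $i+l$ with $l\ge1$, and
$$(i-l)(N-i+l)+(i+l)(N-i-l)=2i(N-i)-2l^2.$$
By (14), one of these two subspaces, say $W''$ of dimension $i''$, satisfies $|v_{W''}|_t\le C_2r\cdot r^{i''(N-i'')}$. Then $\mathrm{ht}(W'')>t+3C_0n=f(y)$, a contradiction.

To verify (b), take the nonzero components in the nontrivial $V_j$ of the vectors $v_W$ with $\mathrm{ht}(W)>t$. There are at most $2^N$ of them. Put $c_0=\min(\lambda/\gamma,C_0)$.

If $g\in\mathcal G^n$ expands all these components by $e^{\lambda n}$, then for these $W$ we have $|gv_W|_{f(y)-c_0n}\ge|v_W|_{f(y)}$. Hence $\mathrm{ht}(gW)\le f(y)-c_0n$. Every other $W$ satisfies $\mathrm{ht}(gW)\le t+C_0n\le f(y)-c_0n$. This proves (b).

**Rank one.** The description of the cusps by disjoint horoballs [GR] provides a representation $\tilde V$ of $S$ and a $\Gamma_S$-invariant set $\mathcal V\subset\tilde V\setminus\{0\}$ with the following properties.

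* The lines through $\mathcal V$ lie in one compact $S$-orbit, whose stabilizers are minimal parabolic subgroups.
* For each $s\in S$, at most one $v\in\mathcal V$, up to sign, has $\|sv\|<1$.
* The function $f(s\Gamma_S)=\max\big(0,\max_{v\in\mathcal V}-\log\|sv\|\big)$ is proper.

Condition (a) holds with $C_0=\max_{g\in\mathcal G}\log\|g\|_{\tilde V}$. Write $\tilde V=\tilde V^G\oplus V$ as $G$-modules.

Minimal parabolic subgroups are amenable, while $G$ has no compact factors because $U$ is expanding. So no line in the compact orbit is $G$-fixed. Consequently the $V$-component of $sv$ has norm at least $c\|sv\|$, for a constant $c>0$.

For large $n$, condition (b) now holds with $q=1$, $R=2C_0n$ and $c_0=\min(\lambda/2,C_0)$: use the $V$-component of the unique short vector.

This proves tightness. By (13), every orbit limit is a probability measure.

### 4.3. Singular sets

Let $C_L(G)$ be the centralizer of $G$ in $L$. By Ratner's theorem and [BQ3, Proposition 2.1], the points with nondense $G$-orbit are covered by countably many sets $FY$; see also [Shi, §2]. Here $F\subset C_L(G)$ is compact, and $Y$ is a proper closed $G$-invariant homogeneous subspace.

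Fix such $F$ and $Y$, and fix $\varepsilon>0$. By §4.2 there is a compact set $Z$ with $\bar d\{k:x_k\notin Z\}\le\varepsilon$ almost surely. Write $\mathrm{Lie}(L)=\mathfrak c\oplus V$ as $G$-modules, where $\mathfrak c=\mathrm{Lie}(C_L(G))$ and $V^G=0$.

For $c\in F$, let $\mathfrak s_c$ be the Lie algebra of the stabilizer of $cY$. Choose a $G$-invariant decomposition
$$\mathrm{Lie}(L)=\mathfrak t_c\oplus\mathfrak z_c\oplus\mathfrak s_c,\qquad\mathfrak t_c\subset V,\quad\mathfrak z_c\subset\mathfrak c.$$
The set $cY$ is a closed embedded submanifold. So for some $\eta_c\in(0,1)$, the map
$$(v,z,y')\mapsto\exp(v)\exp(z)y'\qquad\big(v\in\mathfrak t_c,\ z\in\mathfrak z_c,\ \|v\|,\|z\|<\eta_c,\ y'\in cY\big)$$
is open, and each point of $Z$ has at most one preimage.

The set $Y_c'=\{\exp(z):z\in\mathfrak z_c,\ \|z\|<\eta_c\}\,cY$ is $G$-invariant. It contains $c'Y$ for all $c'\in C_L(G)$ near $c$. Choose $c_1,\dots,c_q$ with $FY\subset\bigcup_jY'_{c_j}$, and define
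$$f(y)=\sup\Big(\{0\}\cup\big\{-\log\|v\|:\ j\le q,\ v\in\mathfrak t_{c_j},\ y\in\exp(v)Y'_{c_j}\big\}\Big).$$
Points in the closure of $Y'_{c_j}$ have nondense $G$-orbits, so $f$ is finite on $Gx$.

The vectors occurring in this definition for $gy$ are exactly the $\mathrm{Ad}(g)$-images of those occurring for $y$. This gives (a), with $C_0=\max_{g\in\mathcal G}\log\|\mathrm{Ad}\,g\|$.

For $y\in Z$, at most $q$ of these vectors are shorter than $\eta=\min_j\eta_{c_j}$. Using those vectors, (b) holds for every $n$, with $c_0=\min(\lambda,C_0)$ and $R=\log(1/\eta)+2C_0n$.

Lemma 4.2 gives $\bar d\{k:f(x_k)\ge R'\}\le2C_1\varepsilon$, where $C_1$ does not depend on $\varepsilon$, $Z$ or $q$. The set $\{f>R'+C_0\}$ contains a neighbourhood of $FY$. By (13), almost surely every orbit limit satisfies
$$\nu(FY)\le2C_1\varepsilon\,\frac{\max_i\tau_i}{\min_i\tau_i}.$$
Let $\varepsilon\to0$ along a sequence, and take the union over the countably many sets $FY$. This proves Proposition 4.1. ∎

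## 5. Unipotent invariance and the proof of Theorem A

**Proposition 5.1.** *Almost surely, every orbit limit is $U$-invariant.*

*Proof.* **Step 1: a stationary system.** Fix a typical sample $\omega$, and with it the automorphism $D$. Let $Q$ be any limit point of the empirical measures of the sequence
$$(\sigma^k\omega,x_k,\kappa_k)\in\Omega\times L/\Gamma\times K.$$
By Proposition 4.1, $Q$ is a probability measure. Its first marginal is $\mathbb P$. By (11), it is the law of a stationary system on $X=L/\Gamma\times K$, for the smooth bi-Lipschitz diffeomorphisms
$$f_i(y,\kappa)=\big(a_{\tau_i}\,D\kappa(b_i)\,y,\ \kappa k_i\big).$$
Here the compact Lie group $K$ carries a bi-invariant metric.

We claim that $h^+=0$ for this system. Let $p_i(\omega^-)=\mathbb P(\omega_1=i\mid\omega^-)$, and let $F$ run through a countable dense set of compactly supported continuous functions. The martingale law of large numbers gives, almost surely,
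$$\frac1N\sum_{k<N}F\big((\sigma^k\omega)^-,x_k,\kappa_k\big)\Big(\mathbf 1_{\omega_{k+1}=i}-p_i\big((\sigma^k\omega)^-\big)\Big)\to0.$$
Approximate $p_i$ in $L^1(\mathbb P)$ by a sequence of continuous functions, and control the errors by Birkhoff's theorem. It follows that $\int F\cdot(\mathbf 1_{\omega_1=i}-p_i)\,dQ=0$ for every limit point $Q$. This proves the claim.

In Steps 2–4, $D$ stays fixed and $(\omega,y,\kappa)$ denotes a random point with law $Q$.

**Step 2: $h^-=0$.** We have $f^n_\omega(y,\kappa)=(g_ny,\kappa\kappa_n)$, where $g_n=a_{t_n}D\kappa(u_n)$. Identify the tangent spaces of $X$ with $\mathrm{Lie}(L)\oplus\mathrm{Lie}(K)$. The derivative of $f_\omega^n$ acts on $\mathrm{Lie}(L)$ by $\mathrm{Ad}(g_n)$, and acts isometrically on the quotient. Hence $\chi(W)\ge\chi(W_0)$, where $W_0=W\cap\mathrm{Lie}(L)$.

Represent $W_0$ by a vector $w\in\bigwedge^*\mathrm{Lie}(L)$. By (10), $\chi(W_0)$ is the exponential growth rate of $\|a_{t_n}D\kappa(u(\omega))\,w\|$. If $w$ is $G$-fixed, this rate is zero.

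Otherwise, $u\mapsto\pi_+(D\kappa(u)w)$ is a nonzero polynomial map, since $U$ is expanding. By Step 1, the conditional law of $u(\omega)$ given $(\omega^-,y,\kappa)$ is $\mu_{\omega^-}$. So by Lemma 3.1 the rate is almost surely positive.

Thus $\theta=0$, and Theorem B gives $h^-=0$.

**Step 3: passing to the flow coordinate.** Put $z=D\kappa(u(\omega))\,y$. By (10), $(\omega,z,\kappa)$ is a stationary system for the maps
$$(z,\kappa)\mapsto(a_{\tau_i}z,\kappa k_i).$$
Given $\omega^+$, the pairs $(z,\kappa)$ and $(y,\kappa)$ determine each other. So the new system also has $h^-=0$. We show that it has $h^+=0$ as well.

Put $z_n=a_{t_n}z$. The variable $t_n$ takes at most $(n+1)^{|A|}$ values, so
$$I(z;\omega_1^n)\le I(z_n,t_n;\omega_1^n)\le I(z_n;\omega_1^n)+O(\log n).$$
Let $[\kappa]$ be the cell of $\kappa$ in a Voronoi partition of $K$ at scale $r$. Then
$$I(z,[\kappa];\omega_1^n)=I(z;\omega_1^n)+H([\kappa]\mid z)-H([\kappa]\mid z,\omega_1^n).$$
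Compare this with the same identity for $(z_n,\kappa\kappa_n)$. The middle terms agree by stationarity. The last terms differ by $O(1)$, uniformly in $r$ and $n$: given $\omega_1^n$, the points $z$ and $z_n$ determine each other, and $\kappa\mapsto\kappa\kappa_n$ is an isometry. Letting $r\to0$, we obtain
$$I(z,\kappa;\omega_1^n)\le I(z_n,\kappa\kappa_n;\omega_1^n)+O(\log n).$$
Lemma 2.1 now gives $h^+\le h^-=0$.

**Step 4: invariance.** Let $\xi$ and $\eta$ be the conditional laws of $y$ and $z$, respectively, given $(\omega,\kappa)$. Both systems have $h^+=0$, so *both* $\xi$ and $\eta$ depend only on $(\omega^-,\kappa)$. Yet by definition
$$\eta=D\kappa(u(\omega))\,\xi.$$
Hence the closed subgroup $S(\omega,\kappa)=\{u\in U:u\eta=\eta\}$ contains $D\kappa(uu'^{-1})$ for $\mu_{\omega^-}\otimes\mu_{\omega^-}$-almost every $(u,u')$. By Lemma 3.1, $S$ is Zariski dense in $U$. It is therefore cocompact [Rag, Theorem 2.1]. Write $U=BS$ with $B$ compact.

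The map $\hat\sigma(\omega,\kappa)=(\sigma\omega,\kappa k_{\omega_1})$ is invertible and measure preserving, and $\eta\circ\hat\sigma=a_{\tau_{\omega_1}}\eta$. It follows that $S\circ\hat\sigma^{-n}=\delta_{s_n}(S)$ for some $s_n\to\infty$.

Let $\rho=\sup_{u\in U}\mathrm{dist}(u,S)$, for a right-invariant metric on $U$. Since $U=\delta_{s_n}(B)\,\delta_{s_n}(S)$, we have $\rho\circ\hat\sigma^{-n}\to0$ almost surely. These variables all have the same law, so $\rho=0$. Thus $S=U$, and $\eta$ is $U$-invariant.

**Step 5: orbit limits.** Let $\nu$ be an orbit limit. Split the orbit at the times $t_k$, pass to a subsequence, and use (12). For some $Q$ as above we get
$$\nu=\frac1{\mathbb E\,\tau_{\omega_1}}\int\int_0^{\tau_{\omega_1}}a_t\,\eta(\omega,\kappa)\,dt\,dQ.$$
Since $a_t$ normalizes $U$, the measure $\nu$ is $U$-invariant. ∎

*Proof of Theorem A.* We use the theorem of Shah and Weiss [ShW], in the form stated in [Shi, Theorem 2.7]. It says that if $U$ is expanding and $m$ is an absolutely continuous probability measure on $U$, then for every $y\in L/\Gamma$ and every $F\in C_c(L/\Gamma)$,
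$$\int F(a_tuy)\,dm(u)\to\int F\,dm_{\overline{Gy}}\qquad(t\to\infty).$$

Let $\nu$ be an orbit limit of a typical $\omega$. It is invariant under $(a_t)$. By Propositions 4.1 and 5.1, it is a $U$-invariant probability measure, and $\overline{Gy}=L/\Gamma$ for $\nu$-almost every $y$. By dominated convergence,
$$\int F\,d\nu=\iint F(a_tuy)\,dm(u)\,d\nu(y)\longrightarrow\int F\,dm_{L/\Gamma}.$$
So every orbit limit equals $m_{L/\Gamma}=m_{\overline{Gx}}$. ∎

## 6. Applications

*Proof of Corollary 1.* Take $L=G=\mathrm{SL}_2(\mathbb R)$ and $\Gamma=\mathrm{SL}_2(\mathbb Z)$. Let $U\cong\mathbb R$ be the upper unipotent group, and let $\psi_i(s)=(s+i)/\beta$ for integers $0\le i<\beta$. Let $\mathbb P$ be the two-sided extension of the process of greedy $\beta$-digits under $\mu$. Then $u(\omega)$ has law $\mu$, and $\omega_1=\lfloor\beta u(\omega)\rfloor$ almost surely.

The event that $\mu_{\omega^-}$ is a point mass is forward invariant, so it has probability $0$ or $1$. In the second case the past determines $\omega_1$, and the entropy is zero. Hence $\mathbb P$ is nondegenerate.

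By Theorem A, for $\mu$-almost every $s$ the lattices $\left(\begin{smallmatrix}1&\pm\varphi(s)\\0&1\end{smallmatrix}\right)\mathbb Z^2$ equidistribute under the geodesic flow. This implies that the fractional part of $\varphi(s)$ equidistributes under the Gauss map [SiW, §13]. ∎

*Proof of Corollary 2.* Put $d=mn$ and use base-$b$ digits. In the product case, $\mu_{\omega^-}$ is a product of measures none of which is a point mass. It is therefore not carried by a hyperplane.

In the ergodic case, the event that $\mu_{\omega^-}$ is carried by a hyperplane is forward invariant, so it has probability $0$ or $1$. A hyperplane meets $O(b^{(d-1)k})$ of the $b$-adic cubes of level $k$ in $[0,1)^d$. If the event had probability $1$, we would have
$$k\,h(\mu)=H(\omega_1^k\mid\omega^-)\le(d-1)k\log b+O(1)$$
for all $k$, contrary to the hypothesis. In both cases Theorem A applies. ∎

**Shi's theorem.** Suppose that $U$ is abelian, and choose coordinates in which conjugation by $a_1$ is $\mathrm{diag}(\beta_1,\dots,\beta_d)$. Take the product of the Parry measures of the maps $s\mapsto\beta_is\bmod1$. This measure is equivalent to Lebesgue measure on $[0,1]^d$, and its digit process is nondegenerate by the product argument above. Theorem A, applied to countably many $U$-translates of $x$, gives [Shi, Theorem 1.2].

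**Measure rigidity.** Let $b\ge2$ be an integer, and let $\mu$ be an ergodic $T_b$-invariant probability measure of positive entropy other than Lebesgue measure. Then *$\mu$ is singular to every Gauss-invariant probability measure.*

Indeed, by Corollary 1, $\mu$ is carried by the Gauss-normal numbers. By the ergodic theorem, any Gauss-invariant probability measure restricts on this set to a multiple of the Gauss measure. The Gauss measure is absolutely continuous, while $\mu$ is singular to Lebesgue measure.
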